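\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bF}{\mathbf F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[De Giorgi--Nash theory for the $p$-Laplace system]
{The De Giorgi--Nash theorem and the Wiener criterion for the
$p$-Laplace system}
\author{Claude}
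\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions to the $p$-Laplace system with bounded measurable
coefficients are shown to be H\"older continuous if $(n-1)|p-2|<p$.
For $p<2$ this range is sharp up to its endpoint: a bounded
discontinuous solution is constructed for every $n\ge3$ and
$1<p<2-\frac2n$. Thus, in three dimensions, the De Giorgi--Nash theorem
holds for $p>\frac43$ and fails for $p<\frac43$. In the same range we
obtain pointwise maximal function estimates for data in divergence form,
and we prove that the Wiener test characterizes regular boundary points.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the $p$-Laplace system with measurable coefficients
\begin{equation}\label{sys}
 -\Div\bA(x,\nabla\bu)=-\Div\bF\quad\text{in }\Omega,\qquad
 \bA(x,\bP)=\big(\bP\sA(x)\cdot\bP\big)^{\frac{p-2}2}\,\bP\sA(x).
\end{equation}
The set $\Omega\subset\R^n$ is open, $n\ge2$, $1<p<\infty$, the unknown
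$\bu$ takes values in $\R^N$, and $\bF$ takes values in $\R^{N\times n}$.
The symmetric $n\times n$ matrix $\sA$ is only assumed to be measurable
and to satisfy
\begin{equation}\label{ell}
 \Lambda^{-1}I\le\sA(x)\le\Lambda I .
\end{equation}
The choice $\sA=I$ gives the usual $p$-Laplace system. General $\sA$
appear as soon as one passes to a heterogeneous medium, a rough
Riemannian metric, or bi-Lipschitz coordinates. We ask whether solutions
are continuous, in the interior and at a rough boundary.

In the linear case $p=2$ the system decouples. The theorem of De Giorgi
and Nash \cite{DG57,Nash} then gives H\"older continuity when $\bF=0$,
and estimates for general $\bF$ follow by comparison. A boundary point
is regular exactly when Wiener's integral diverges \cite{LSW}.

For $p\ne2$ and $N=1$ the picture is the same. H\"older continuity is
classical, see \cite{HKM}. The sufficiency of the Wiener condition is due
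to Maz'ya \cite{Maz} and Gariepy and Ziemer \cite{GZ}, and its necessity
to Kilpel\"ainen and Mal\'y \cite{KM}. For $N\ge2$ and $\sA=I$,
Uhlenbeck's theorem \cite{Uhl} gives a H\"older continuous gradient; see
\cite{Ok} for a recent extension. This theorem underlies the pointwise
Calder\'on--Zygmund estimates of Breit, Cianchi, Diening, Kuusi and
Schwarzacher \cite{BCDKS}, their global version in regular domains
\cite{BCDS}, and the potential estimates of \cite{CS,KuMi}. It is proved
by differentiating the system, and so it gives no information under
\eqref{ell} alone.

General systems with measurable coefficients may have unbounded
solutions \cite{DG68}. This cannot happen for \eqref{sys} with $\bF=0$,
whose solutions are locally bounded and satisfy a convex hull property
\cite{Mei,BDNS}. Their continuity follows from hole filling \cite{Wid}
if $p>n-\varepsilon$, and from a perturbation argument if
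$|p-2|<\varepsilon$, where $\varepsilon$ depends on $\Lambda$. As far as
we know, the question has otherwise remained open for $n\ge3$. We also
know of no vectorial Wiener criterion for $p\neq2$, even if $\sA=I$.

We show that the answer depends on $p$ and $n$. The relevant condition is
\begin{equation}\label{range}
 (n-1)|p-2|<p,\qquad\text{that is,}\qquad
 2-\frac2n<p<2+\frac2{n-2}.
\end{equation}
Below, $\mean{f}_B=\fint_Bf\,dx$, and balls $B_r$, $B_R$ appearing in
the same formula are concentric.

\begin{theorem}\label{holder}{\bf [H\"older continuity]}
Let $n\ge2$ and $N\ge1$, and assume \eqref{ell} and \eqref{range}. There
exist $\alpha\in(0,1)$ and $c$, depending only on $n,N,p,\Lambda$, such
that every local weak solution $\bu\in W^{1,p}_{\rm loc}(\Omega)$ to
\eqref{sys} with $\bF=0$ satisfies
\begin{equation}\label{osc}
 \osc_{B_r}\bu\le c\Big(\frac rR\Big)^{\alpha}
 \Big(\fint_{B_R}|\bu-\mean{\bu}_{B_R}|^p\,dx\Big)^{\frac1p}
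 \qquad\text{if }B_R\Subset\Omega,\ r\le\tfrac R2 .
\end{equation}
\end{theorem}

The lower bound in \eqref{range} cannot be lowered, and some upper bound
is needed in high dimensions.

\begin{theorem}\label{counter}{\bf [Discontinuous solutions]}
Assume that either
\[
 \text{\rm (i)}\ \ n\ge3,\ \ 1<p<2-\frac2n,\qquad\text{or}\qquad
 \text{\rm (ii)}\ \ n\ge6,\ \ 4+\frac4{n-3}<p<n .
\]
Then there exist $\sA$ satisfying \eqref{ell} for some $\Lambda$, and a
bounded local weak solution $\bu:\R^n\to\R^2$ to \eqref{sys} with
$\bF=0$, such that $|\nabla\bu(x)|\le c/|x|$ and $\bu$ has no limit at
the origin.
\end{theorem}

\begin{remark}\label{open}
Solutions are H\"older continuous for $p>n$ by Morrey's embedding. The
two theorems therefore decide the problem for all $p\neq\frac43$ if
$n=3$, and for all $p\le2$ other than $2-\frac2n$ in every dimension. We
do not settle the endpoint $p=2-\frac2n$. Nor do we settle, for $n\ge4$,
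the exponents in $[2+\frac2{n-2},n)$ which are not covered by (ii).
\end{remark}

Theorem \ref{holder} leads to a counterpart, for measurable
coefficients, of the weighted sharp maximal function estimate of
\cite{BCDKS}. It controls the oscillation of $\bu$, since that of
$\nabla\bu$ need not decay even if $p=2$.

\begin{theorem}\label{pointwise}{\bf [Pointwise estimate]}
Assume \eqref{ell} and \eqref{range}, and let $0\le\beta<\alpha$. Let
$\bF\in L^{p'}_{\rm loc}(\Omega)$, and let $\bu$ be a local weak solution
to \eqref{sys}. If $B_R=B_R(x)\Subset\Omega$, then
\begin{multline}\label{pw}
 \sup_{r\le R}\frac1{r^{\beta}}
 \Big(\fint_{B_r}|\bu-\mean{\bu}_{B_r}|^p\,dy\Big)^{\frac1p}\\
 \le c\sup_{r\le R}r^{1-\beta}
 \Big(\fint_{B_r}|\bF-\mean{\bF}_{B_r}|^{p'}dy\Big)^{\frac1p}
 +cR^{1-\beta}\Big(\fint_{B_R}|\nabla\bu|^p\,dy\Big)^{\frac1p},
\end{multline}
where $c=c(n,N,p,\Lambda,\beta)$.
\end{theorem}

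In particular, $\bu$ is locally H\"older continuous if, in addition,
$\bF\in L^q_{\rm loc}$ for some $q>\frac n{p-1}$. For the solutions of
Theorem \ref{counter}, inequality \eqref{pw} fails for every $\beta>0$.

Next, let $\Omega$ be bounded. Given
$\bg\in W^{1,p}(\R^n)\cap C(\R^n)$, let $\bu$ solve \eqref{sys} with
$\bF=0$ and $\bu-\bg\in W^{1,p}_0(\Omega)$, and put $\bu=\bg$ outside
$\Omega$. A point $x_0\in\partial\Omega$ is called regular if
$\bu(x)\to\bg(x_0)$ as $x\to x_0$, for every such $\bg$. We set
\[
 \mathcal W(t)=\big(t^{p-n}\capa_p(\overline B_t(x_0)\setminus\Omega,
 B_{2t}(x_0))\big)^{\frac1{p-1}} .
\]

\begin{theorem}\label{wiener}{\bf [Wiener criterion]}
Assume \eqref{ell}, \eqref{range} and $p\le n$. A point
$x_0\in\partial\Omega$ is regular if and only if
$\int_0^1\mathcal W(t)\frac{dt}t=\infty$. Moreover, for balls centered
at $x_0$ with $r<R$,
\begin{equation}\label{mazya}
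 \sup_{B_r}|\bu-\bg(x_0)|\le 8\sup_{B_R}|\bg-\bg(x_0)|
 +c\exp\Big(-\frac1c\int_r^R\mathcal W(t)\frac{dt}t\Big)
 \sup_{B_R}|\bu-\bg(x_0)|,
\end{equation}
where $c=c(n,N,p,\Lambda)$.
\end{theorem}

We close this section by describing the proofs. Let $K$ be the convex
hull of the values of $\bu$ on a ball. Following a familiar strategy for
diagonal systems, see \cite{Caf}, we try to cut a cap off $K$ when the
ball shrinks. The distance $v$ of $\bu$ from a supporting plane of $K$
solves a linear equation with weight $|\nabla\bu|^{p-2}$. This weight is
not comparable with $|\nabla v|^{p-2}$, and the resulting loss in
De Giorgi's iteration is a power of the ratio $\Theta$ between the
diameter and the depth of the cap. We use radial cut-off functions and
the Sobolev inequality on spheres, as Bella and Sch\"affner \cite{BS} do
for nonuniformly elliptic equations, to reduce this power to
$(n-1)|p-2|/p$. The new step is to average over all supporting planes.
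For every convex body, the average absorbs any power of $\Theta$ below
one. This is the origin of \eqref{range}.

The counterexamples show how the loss can really occur. The solution
maps a cone over a fractal curve onto the unit circle, with a gradient
that vanishes there, as in Whitney's example \cite{Whi}. The cone is
surrounded by infinitely many layers in which $|\nabla\bu|^{p-2}$ is
alternately high and low. These layers carry the flux away before it
reaches the cone. The geometry is produced by a self-similar
construction akin to the bi-Lipschitz embeddings of Grushin planes by
Wu \cite{Wu} and Romney and Vellis \cite{RV}.

\section{Decay estimates}\label{decay}

In this section we assume \eqref{ell} and \eqref{range}, and we set
$\gamma=|p-2|/p$, so that $(n-1)\gamma<1$. Constants $c$ depend only on
$n,N,p,\Lambda$ unless otherwise stated, and $\sup$ and $\inf$ of
functions are essential ones.

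One setting covers both interior and boundary points. Let
$\bu\in W^{1,p}(B_2)$ take values in a compact convex set
$K\subset\R^N$. Let $G\subset\R^N$ be a closed set, which is empty in
the interior case. We assume that
\begin{equation}\label{weak}
 \int_{B_2}\bA(x,\nabla\bu)\cdot\nabla\big(\eta\,\Psi(\bu)\big)\,dx=0
\end{equation}
for every Lipschitz function $\eta$ with compact support in $B_2$, and
every locally Lipschitz map $\Psi:\R^N\to\R^N$ vanishing on $G$.

Let $\mathbb B$ be the unit ball of $\R^N$, and let
$h_K(\nu)=\max_{\xi\in K}\nu\cdot\xi$. For $\nu\in\mathbb B$ and
$\delta>0$ define
\begin{gather*}
 v_\nu=h_K(\nu)-\nu\cdot\bu\ge0,\qquad
 C(\nu,\delta)=\{\xi\in K:\ h_K(\nu)-\nu\cdot\xi<\delta\},\\
 \Theta(\nu,\delta)=1+\delta^{-1}\diam C(\nu,\delta).
\end{gather*}
We call $(\nu,\delta)$ admissible if $h_K(\nu)-\nu\cdot\xi\ge\delta$ for
all $\xi\in G$. The aim of the section is the following substitute for
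the weak Harnack inequality.

\begin{proposition}\label{main}
For every $\kappa>0$ there exists
$\varepsilon=\varepsilon(n,N,p,\Lambda,\kappa)\in(0,1)$ with the
following property. Let $\delta>0$, and let $\mathcal N\subset\mathbb B$
have measure at least $\kappa$. Assume that, for every
$\nu\in\mathcal N$, the pair $(\nu,\delta)$ is admissible and
$|\{v_\nu\ge\delta\}\cap B_1|\ge\kappa$. Then
$\inf_{B_{1/2}}v_\nu\ge\varepsilon\delta$ for all $\nu$ in a subset of
$\mathcal N$ of measure at least $\kappa/2$.
\end{proposition}

\subsection{Preliminary estimates}

Write $w=|\nabla\bu|$. Then $\bA(x,\nabla\bu)=\nabla\bu\,\sB$, where
$\sB$ is symmetric and
\begin{equation}\label{B}
 c^{-1}w^{p-2}I\le\sB\le c\,w^{p-2}I .
\end{equation}
Both $\sB$ and $w^{p-2}$ are taken to be zero where $w=0$.

\begin{lemma}\label{cacc}
Let $(\nu,\delta)$ be admissible, $v=v_\nu$ and
$\Theta=\Theta(\nu,\delta)$. Let $0<l<k\le1$, and let $\eta$ be a
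Lipschitz function with compact support in $B_2$, with $0\le\eta\le1$.
Then
\[
 \|\nabla(l\delta-v)_+\|_{L^p(\{\eta=1\})}\le
 \frac{c\,\delta\,\Theta^{\gamma}}{k-l}\,
 \|\nabla\eta\|_{L^p(\{v<k\delta\})} .
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $\delta=1$. Let $\phi=(k-v)_+$, so that
$0\le\phi\le1$ and $|\nabla\phi|\le w$. Put
\[
 E=\int w^{p-2}|\nabla\phi|^2\eta^p,\qquad
 T=\int w^p\phi^2\eta^p,\qquad
 m=\int_{\{v<k\}}|\nabla\eta|^p .
\]
The test function $\nu\phi\eta^p$ gives
\begin{equation}\label{normal}
 E\le c\int w^{p-2}|\nabla\phi|\,\phi\,\eta^{p-1}|\nabla\eta| .
\end{equation}
Fix $\xi_0\in C(\nu,1)$. Then $|\bu-\xi_0|\le\Theta$ where $\phi>0$. The
test function $(\bu-\xi_0)\phi^2\eta^p$ and H\"older's inequality give
$T\le c\Theta(TE)^{1/2}+c\Theta T^{1/p'}m^{1/p}$. Hence
\begin{equation}\label{tangential}
 T\le c\Theta^2E+c\Theta^pm .
\end{equation}

Let $p\ge2$. By \eqref{normal},
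\[
 E\le c\int w^{p-2}\phi^2\eta^{p-2}|\nabla\eta|^2
 \le cT^{1-2/p}m^{2/p}.
\]
Together with \eqref{tangential} this yields $T\le c\Theta^pm$, and then
$\int|\nabla\phi|^p\eta^p\le E\le c\Theta^{p-2}m$.

Let $p<2$. Now
$w^{p-2}|\nabla\phi|\le(w^{p-2}|\nabla\phi|^2)^{1/p'}$. So
\eqref{normal} gives $E\le cm$, and \eqref{tangential} gives
$T\le c\Theta^2m$. Since $\phi\ge k-l$ on $\{v<l\}$,
\[
 \int_{\{v<l\}}|\nabla v|^p\eta^p
 \le E^{p/2}\Big(\frac T{(k-l)^2}\Big)^{1-p/2}
 \le c\Big(\frac{\Theta}{k-l}\Big)^{2-p}m .\qedhere
\]
\end{proof}

The next lemma involves only the convex set $K$.

\begin{lemma}\label{convex}
Let $0<s<1$. For every $\delta>0$ and $\xi\in K$,
\[
 \int_{\{\nu\in\mathbb B:\ \xi\in C(\nu,\delta)\}}
 \Theta(\nu,\delta)^s\,d\nu\le c(N,s).
\]
\end{lemma}

\begin{proof}
The set $U$ over which we integrate is open and convex, because $h_K$ is
convex. Let $d(\nu)$ be the distance of $\nu\in U$ from $\partial U$.
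If $\xi'\in C(\nu,\delta)$ and $|e|<d(\nu)$, then
\[
 (\nu+e)\cdot(\xi'-\xi)\le h_K(\nu+e)-(\nu+e)\cdot\xi<\delta,
 \qquad \nu\cdot(\xi'-\xi)>-\delta .
\]
Thus $e\cdot(\xi'-\xi)<2\delta$. It follows that
$|\xi'-\xi|\le2\delta/d(\nu)$ and $\Theta(\nu,\delta)\le1+4/d(\nu)$.
The sets $\{d>t\}$ are convex subsets of $\mathbb B$, so their
perimeters are bounded by that of $\mathbb B$. By the coarea formula,
$\int_Ud^{-s}\,d\nu\le c(N)\int_0^1t^{-s}\,dt$.
\end{proof}

\subsection{The case of a cap which is seldom visited}

\begin{lemma}\label{dg}
There exists $\varepsilon_0=\varepsilon_0(n,N,p,\Lambda)>0$ such that,
if $(\nu,\delta)$ is admissible and
\[
 \Theta(\nu,\delta)^{(n-1)\gamma}\,|\{v_\nu<\delta\}\cap B_1|
 \le\varepsilon_0,
\]
then $v_\nu\ge\delta/2$ a.e.\ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Take $\delta=1$, drop $\nu$ from the notation, and let
$\mu=|\{v<1\}\cap B_1|$. We may assume that $\mu>0$. Put
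$r_j=k_j=\frac12+2^{-j-1}$ and $S_r=\partial B_r$. We construct numbers
$y_j$ and sets $I_j\subset(r_{j+1},r_j)$, with
$|I_j|\ge\frac12(r_j-r_{j+1})$, such that
\begin{equation}\label{induct}
 \mathcal H^{n-1}(S_r\cap\{v<k_j\})\le y_j\mu\qquad\text{for }r\in I_j .
\end{equation}
By Chebyshev's inequality we can start with $y_0=8$.

Given $I_j$, let $\eta(x)=|I_j\cap(|x|,1)|/|I_j|$. This function equals
$1$ on $B_{r_{j+1}}$. Its gradient is bounded by $c2^j$ and vanishes
a.e.\ where $|x|\notin I_j$. Let
$\psi=(\frac12(k_j+k_{j+1})-v)_+$. If $\varepsilon_0$ is small, then
$\psi$ vanishes on half of $B_{1/2}$. Lemma \ref{cacc} and Poincar\'e's
inequality therefore give
\begin{equation}\label{psi}
 \|\psi\|_{W^{1,p}(B_{r_{j+1}})}\le c\,4^j\Theta^\gamma(y_j\mu)^{1/p}.
\end{equation}
By Chebyshev's inequality there is a set $I_{j+1}$ of the required
measure such that, for $r\in I_{j+1}$,
\[
 \|\psi\|_{W^{1,p}(S_r)}\le c\,8^j\Theta^\gamma(y_j\mu)^{1/p},\qquad
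 \mathcal H^{n-1}(S_r\cap\{\psi>0\})\le c\,2^j\mu .
\]
For $1\le q\le p$, H\"older's inequality then shows that
\begin{equation}\label{sphere}
 \|\psi\|_{W^{1,q}(S_r)}\le c\,16^j\Theta^\gamma y_j^{1/p}\mu^{1/q}.
\end{equation}

Let $n\ge3$. Choose $q\in[1,p]$ with $q<n-1$ such that the exponent
$q^*$, given by $\frac1{q^*}=\frac1q-\frac1{n-1}$, exceeds $p$. Since
$\psi\ge2^{-j-3}$ on $\{v<k_{j+1}\}$, the Sobolev inequality on $S_r$ and
\eqref{sphere} give \eqref{induct} for $j+1$, with
\[
 y_{j+1}=\big(c\,32^j\,\Theta^\gamma\mu^{\frac1{n-1}}\big)^{q^*}
 y_j^{q^*/p}.
\]
By assumption $\Theta^\gamma\mu^{1/(n-1)}\le\varepsilon_0^{1/(n-1)}$.
Hence, for small $\varepsilon_0$, the sequence $y_j$ tends to zero faster
than any exponential, and \eqref{psi} proves the lemma.

If $n=2$, use \eqref{sphere} with $j=0$ and $q=1$. It gives
$\sup_{S_r}\psi\le c\varepsilon_0$ for $r\in I_1$. So we can take
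$y_1=0$, and \eqref{psi} with $j=1$ concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{main}, concluded}

Here constants may also depend on $\kappa$. Fix $s$ with
$(n-1)\gamma<s<1$, and set
\[
 \delta_j=4^{-j}\delta,\qquad \Theta_j=\Theta(\nu,\delta_j),\qquad
 \mu_j=|\{v_\nu<\delta_j\}\cap B_1| .
\]
Apply Lemma \ref{convex} with $\xi=\bu(x)$ and integrate over $B_1$. By
Fubini's theorem, $\int_{\mathbb B}\Theta_j^s\mu_j\,d\nu\le c_0$ for
every $j$. Let $J$ be a large integer. For all $\nu$ outside a set of
measure at most $\kappa/2$ we have
$\sum_{j<J}\Theta_j^s\mu_j\le2c_0J/\kappa$. Fix such a
$\nu\in\mathcal N$. At least $J/2$ of the indices $j<J$ satisfy
\begin{equation}\label{good}
 \Theta_j^s\mu_j\le4c_0/\kappa ,
\end{equation}
and we call them good.

Since $s>(n-1)\gamma$, there is $\varepsilon_1>0$, independent of $J$,
such that \eqref{good} and $\mu_j\le\varepsilon_1$ imply the hypothesis
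of Lemma \ref{dg} at depth $\delta_j$. If this happens for some good
$j$, then $v_\nu\ge4^{-J}\delta$ in $B_{1/2}$, as required.

Suppose that $\mu_j>\varepsilon_1$ for all good $j$. Then
$\Theta_j\le c$ for these indices. Let $j$ be any good index except the
last one, so that $\mu_{j+1}>\varepsilon_1$ by monotonicity. The function
$\psi=\min\{(\delta_j/2-v_\nu)_+,\delta_j/4\}$ vanishes on a subset of
$B_1$ of measure at least $\kappa$, and equals $\delta_j/4$ on
$\{v_\nu<\delta_{j+1}\}$. By the inequalities of Poincar\'e and H\"older,
and by Lemma \ref{cacc},
\[
 \tfrac14\varepsilon_1\delta_j\le\int_{B_1}\psi
 \le c\int_{B_1}|\nabla\psi|
 \le c\,\delta_j(\mu_j-\mu_{j+1})^{1/p'} .
\]
Hence $\mu_j-\mu_{j+1}\ge1/c$ for at least $J/2-1$ indices, with $c$
independent of $J$. Since $\mu_0\le|B_1|$, this is impossible for large
$J$. The proposition follows with $\varepsilon=4^{-J}$. \qed

\section{Proofs of the regularity results}

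We measure a compact convex set by
$\mathcal M(K)=\int_{\mathbb B}h_K(\nu)\,d\nu$, a multiple of its mean
width. This quantity is monotone under inclusion, and it is comparable
with $\diam K$, with constants depending only on $N$.

\begin{proof}[Proof of Theorem \ref{holder}]
We first recall why $\bu$ is locally bounded; see \cite{Mei,BDNS}. The
test function $\eta^p(1-k/|\bu|)_+\bu$ and Young's inequality give, for
$0<k<l$,
\begin{equation}\label{bounded}
 \Big(1-\frac kl\Big)\int_{\{|\bu|>l\}}|\nabla\bu|^p\eta^p
 \le c\int_{\{|\bu|>k\}}|\bu|^p|\nabla\eta|^p .
\end{equation}
De Giorgi's iteration for the scalar function $|\bu|$ turns this into
$\sup_{B_{R/2}}|\bu|\le c(\fint_{B_R}|\bu|^p)^{1/p}$. The same holds for
$\bu-\mean{\bu}_{B_R}$.

Let $K_r$ be the closed convex hull of the essential range of $\bu$ on
$B_r$. It suffices to show that
\begin{equation}\label{shrink}
 \mathcal M(K_{r/4})\le(1-c^{-1})\,\mathcal M(K_r)
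 \qquad\text{for }r\le R/2 .
\end{equation}
By scaling, let $r=2$ and $K=K_2$. Choose $\xi,\xi'\in K$ with
$|\xi-\xi'|=\diam K=:4\delta$, and assume that $\delta>0$. If
$\nu\cdot(\xi-\xi')\ge2\delta$, then
\[
 v_\nu+v_{-\nu}=h_K(\nu)+h_K(-\nu)\ge2\delta .
\]
So one of $v_\nu$, $v_{-\nu}$ is at least $\delta$ on half of $B_1$.
Proposition \ref{main} thus applies with $G=\emptyset$ and
$\kappa=\kappa(n,N)$. We obtain
\[
 \mathcal M(K_2)-\mathcal M(K_{1/2})
 =\int_{\mathbb B}\inf_{B_{1/2}}v_\nu\,d\nu
 \ge\tfrac12\kappa\varepsilon\delta ,
\]
which is \eqref{shrink}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
For $r\le R$, let $\bh\in\bu+W^{1,p}_0(B_r)$ solve the homogeneous system
in $B_r$. Norms in this proof are taken over $B_r$. By minimality,
$\|\nabla\bh\|_p\le c\|\nabla\bu\|_p$. Testing both systems with
$\bu-\bh$ gives
\[
 \int_{B_r}(|\nabla\bu|+|\nabla\bh|)^{p-2}|\nabla\bu-\nabla\bh|^2
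 \le c\,\|\bF-\mean{\bF}_{B_r}\|_{p'}\|\nabla\bu\|_p .
\]
By Young's inequality, for every $\tau>0$,
\[
 \|\nabla\bu-\nabla\bh\|_p\le\tau\|\nabla\bu\|_p
 +c_\tau\|\bF-\mean{\bF}_{B_r}\|_{p'}^{1/(p-1)} .
\]
Theorem \ref{holder} and the inequalities of Caccioppoli and Poincar\'e
show that
$\fint_{B_{\theta r}}|\nabla\bh|^p\le
c\theta^{p(\alpha-1)}\fint_{B_r}|\nabla\bh|^p$ for $\theta\le\frac14$.
Put $e(r)=r^{1-\beta}(\fint_{B_r}|\nabla\bu|^p)^{1/p}$, and let $S$ be
the supremum on the right-hand side of \eqref{pw}. Then
\[
 e(\theta r)\le\big(c\theta^{\alpha-\beta}
 +\tau\theta^{1-\beta-n/p}\big)e(r)+c_{\tau,\theta}S .
\]
Choose $\theta$, and then $\tau$, so that the bracket is at most
$\frac12$. Iteration gives $\sup_{r\le R}e(r)\le c\,e(R)+cS$, and
\eqref{pw} follows from Poincar\'e's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wiener}]
If only the first component of $\bg$ is nonzero, the same is true of
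$\bu$, and the system reduces to the scalar equation. For that equation
the Wiener condition is necessary \cite{KM}. Sufficiency follows from
\eqref{mazya}, because $\bu$ is bounded by \eqref{bounded} with $\eta=1$
and $k>\sup_\Omega|\bg|$. It remains to prove \eqref{mazya}.

Let $x_0=0$, $\bg(0)=0$ and $\omega=\sup_{B_R}|\bg|$. Let $K_\rho$ be the
closed convex hull of $\{0\}$ and the essential range of $\bu$ on
$B_\rho$. Then $\mathcal M(K_\rho)$ is comparable with
$\sup_{B_\rho}|\bu|$. We claim that
\begin{equation}\label{step}
 \mathcal M(K_{\rho/4})\le\big(1-c^{-1}\mathcal W(\rho/8)\big)
 \mathcal M(K_\rho)\qquad\text{if }\rho\le R,\
 \sup_{B_\rho}|\bu|>8\omega .
\end{equation}
Inequality \eqref{mazya} is trivial unless $\sup_{B_r}|\bu|>8\omega$ and
$4r<R$. In that case it follows by taking logarithms in \eqref{step} and
integrating with respect to $d\rho/\rho$ over $(4r,R)$, since
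$\mathcal W\le c(n,p)$.

To prove \eqref{step}, normalize $\rho=2$ and $\sup_{B_2}|\bu|=1$. Then
\eqref{weak} holds with $G=\{|\xi|\le\frac18\}$, and we take $K=K_2$.
Choose $e\in K$ with $|e|=1$, and let $\mathcal N_0\subset\mathbb B$ be
the ball of radius $\frac14$ centered at $\frac34e$. For
$\nu\in\mathcal N_0$ we have $h_K(\nu)\ge\frac12$, and
$h_K(\nu)-\nu\cdot\xi\ge\frac38$ on $G$.

Let $\kappa=\kappa(n,N)$ be small, and let $\varepsilon$ be given by
Proposition \ref{main}. As $\mathcal W$ is bounded, it is enough to show
that
\begin{equation}\label{goal}
 \mathcal W(\tfrac14)\le c\delta\qquad\text{whenever}\qquad
 \frac{2}{\kappa\varepsilon}
 \big(\mathcal M(K_2)-\mathcal M(K_{1/2})\big)<\delta<\frac14 .
\end{equation}
Note that
$h_K(\nu)-h_{K_{1/2}}(\nu)=\min\{h_K(\nu),\inf_{B_{1/2}}v_\nu\}$. So, for
such $\delta$, Proposition \ref{main} shows that the set of
$\nu\in\mathcal N_0$ with $|\{v_\nu\ge\delta\}\cap B_1|\ge\kappa$ has
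measure less than $\kappa$. Since $\kappa$ is small, we can choose
$\nu_1,\dots,\nu_N\in\mathcal N_0$ outside this set, with
$|\det(\nu_1,\dots,\nu_N)|\ge1/c$. On the convex hull of $K\cup G$ define
\[
 l_i(\xi)=\delta+h_K(\nu_i)-\nu_i\cdot\xi,\qquad
 a_i=l_i+\sum_{j=1}^Nl_j,\qquad P=(a_1\cdots a_N)^{1/N}.
\]
The affine functions $a_i$ are positive and comparable with $P$, and
their gradients form a uniformly nondegenerate basis. Moreover
$P\ge\frac38$ on $G$. If $N\kappa<|B_{1/2}|$, then also
$\inf_{B_{1/2}}P(\bu)\le4N\delta$.

For $s\ge0$ let $\chi_s(t)=t^{-s}(\frac38-t)_+$ and
$\Psi=\chi_s(P)\nabla P$. This map vanishes on $G$, and
$|\Psi|\le c\chi_s(P)$. Given $\zeta\in\R^N$, put
$b_i=\nabla a_i\cdot\zeta/a_i$, and let a bar denote the mean over $i$.
Differentiation gives
\begin{equation}\label{concave}
 -D\Psi\,\zeta\cdot\zeta
 =\chi_s(P)\,P\,\big(\overline{b^2}-\overline b^{\,2}\big)
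 -\chi_s'(P)\,P^2\,\overline b^{\,2}\ge0 .
\end{equation}
For $s>0$ this is at least $c^{-1}\min\{s,1\}\chi_s(P)|\zeta|^2/P$,
because $-\chi_s'(t)\ge s\chi_s(t)/t$. From now on we write $P$ for
$P(\bu)$, and we set $z=\min\{P,\frac14\}$. By \eqref{weak} and Young's
inequality,
\begin{equation}\label{moser}
 \int w^p\,\frac{\chi_s(P)}P\,\eta^p
 \le c\Big(1+\frac1s\Big)^p\int z^{p-1-s}|\nabla\eta|^p
 \qquad\text{for all }s>0 .
\end{equation}
The left-hand side is at least
$c^{-1}\int|\nabla z|^pz^{-1-s}\eta^p$. These inequalities, for all $s>0$
and all cut-off functions, are the only property of positive
supersolutions used in Moser's proof of the weak Harnack inequality; see
\cite{Tru} or \cite[Chapter 3]{HKM}. Consequently
\[
 \|z\|_{L^q(B_{3/4})}\le c\inf_{B_{1/2}}z\le c\delta
 \qquad\text{for some }q=q(n,p)>p-1 .
\]
Fix $s\in(0,p-1)$ with $(1+s)(p-1)\le q$. By H\"older's inequality and
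\eqref{moser},
\[
 \int_{B_{1/2}}w^{p-1}\chi_0(P)
 \le\Big(\int_{B_{1/2}}w^p\frac{\chi_s(P)}P\Big)^{\frac1{p'}}
 \Big(\int_{B_{1/2}}\chi_0(P)P^{(1+s)(p-1)}\Big)^{\frac1p}
 \le c\delta^{p-1}.
\]
For $s=0$, the right-hand side of \eqref{concave} is at least
$|\zeta|^2/c$ where $P<\frac14$. Use \eqref{weak} with this $\Psi$, and
with a cut-off function $\eta$ which equals $1$ on $B_{1/4}$ and is
supported in $B_{1/2}$. We obtain
\[
 \int|\nabla(\eta z)|^p\le c\int_{B_{1/2}}w^{p-1}\chi_0(P)
 +c\int_{B_{1/2}}z^{p-1}\le c\delta^{p-1}.
\]
Finally, $4\eta z=1$ quasi-everywhere on
$\overline B_{1/4}\setminus\Omega$. This proves \eqref{goal}.
\end{proof}

\section{Discontinuous solutions}

This section is independent of the previous two. We write $f\approx g$
if the ratio of $f$ and $g$ lies between positive constants. These
constants may depend on the fixed parameters of the construction, but not
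on the point or on the generation index $j$. We first build coordinates
in which the Euclidean metric is comparable with a singular warped
metric. In these coordinates the solution can be written explicitly.

\subsection{Winding tubes}

\begin{lemma}\label{tubes}
Let $k\ge1$ and $\mathcal C=\{\rho\in\R^k:|\rho|\le1\}\times[0,1]$. There
are integers $\lambda\ge2$ and $M=\lambda^{1+a}$, with $a<k$ as close to
$k$ as we wish, and bi-Lipschitz homeomorphisms $H_j$ of $\mathcal C$,
$j\ge0$, with the following properties. Each $H_j$ is the identity on
$\partial\mathcal C$, we have $H_{j+1}=H_j$ where
$|\rho|\ge\lambda^{-j}$, and
\begin{equation}\label{grushin}
 |dH_j|^2\approx|d\rho|^2+\max\{|\rho|,\lambda^{-j}\}^{-2a}ds^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q\subset\R^{k+1}$ be a unit cube, and let $r=\frac1{100}$. Let $L_0$
be the segment joining the centers of two opposite faces. Let $L_1$ be
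the broken line which starts like $L_0$ and turns at the center of $Q$
towards the center of an adjacent face. Put $\gamma_0=L_0$. Obtain
$\gamma_1$ from $L_1$ by replacing the corner with a slightly smoothed
quarter circle of radius $2r$. Parametrize both arcs regularly on
$[0,1]$, with unit speed near the ends. With an orthonormal normal frame
$(e_l)$, define embeddings $E_i:\mathcal C\to Q$ by
\[
 E_i(\rho,s)=\gamma_i(s)+r\sum_l\rho_le_l(s),\qquad i=0,1 .
\]
The line $L_i$ lies in the tube $E_i(\mathcal C)$, away from its lateral
boundary.

For a large odd $\lambda$, divide $Q$ into cubes of side $1/\lambda$.
Those centered on $L_i$ form a chain of $\lambda$ cubes. In both chains
insert the same detour, inside a fixed box contained in the initial
straight part of the tubes. The detour runs back and forth through every
second layer perpendicular to $L_0$, and never returns to an earlier
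layer. We obtain two chains of $M$ distinct cubes, in which consecutive
cubes share a face, and $\lambda^{k+1}/c(k)\le M<\lambda^{k+1}$. Thus
$M=\lambda^{1+a}$, with $a<k$ and $a\to k$ as $\lambda\to\infty$.

In each cube of the $i$-th chain place the scaled copy of $\gamma_0$ or
$\gamma_1$ which joins its entry and exit faces. The copies form a smooth
simple arc, and the scaled tubes form a tubular neighborhood of it inside
$E_i(\mathcal C)$. This arc is isotopic to $\gamma_i$ in
$E_i(\mathcal C)$, relative to its ends. Indeed, the detour is monotone
in the direction of $L_0$, and near the corner both arcs are planar
graphs.

Call a map $T(\rho,s)=(O(s)\rho,s)$, with $O$ smooth and orthogonal, a
twist. By the isotopy extension theorem and the uniqueness of closed
tubular neighborhoods \cite[Chapters 4 and 8]{Hir}, there is a
diffeomorphism $F_i:\mathcal C\to E_i(\mathcal C)$ which equals $E_i$ on
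$\partial\mathcal C$ and satisfies
\begin{equation}\label{self}
 F_i\Big(\frac\rho\lambda,\frac{m+s}M\Big)=\Sigma\circ E_{i'}\circ
 T(\rho,s)\qquad\text{for }(\rho,s)\in\mathcal C,\ 0\le m<M .
\end{equation}
Here the similarity $\Sigma$ of ratio $1/\lambda$, the index $i'$ and the
twist $T$ depend on $i$ and $m$.

Start with $\widetilde H_0=E_0$. Suppose that $\widetilde H_j$ has the
form $\Sigma\circ E_i\circ T$, with $\Sigma$ of ratio $\lambda^{-j}$, on
each piece $\{|\rho|\le\lambda^{-j}\}\times[mM^{-j},(m+1)M^{-j}]$
rescaled to $\mathcal C$. Define $\widetilde H_{j+1}$ by replacing $E_i$
with $F_i$ on each piece. This changes neither the boundary values nor
the image of the piece. Twists commute with dilations of $\rho$, so
\eqref{self} shows that $\widetilde H_{j+1}$ has the required form on the
next pieces. If $\tau_j$ bounds $|O'|$ in generation $j$, we can take
$\tau_{j+1}=c+\tau_j/M$. Hence the twists are uniformly bi-Lipschitz. On
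a piece of generation $j$, both $\widetilde H_j$ and
$\widetilde H_{j+1}$ therefore pull back the Euclidean metric to one
comparable with $|d\rho|^2+(M/\lambda)^{2j}ds^2$. The maps
$H_j=E_0^{-1}\circ\widetilde H_j$ have the stated properties.
\end{proof}

\subsection{The coordinates}

Let $k=n-2$. Apply Lemma \ref{tubes} in dimension $k$, with output
$\lambda,M,a,H_j$. Apply it also in dimension $1$, with output
$\lambda',M',a',H'_j$. Set
\[
 \beta=a'|p-3|,\qquad \theta=\frac{2a'}{\beta-1}.
\]
We choose $a$ and $a'$ so close to $k$ and $1$ that $\beta>1$ and
\begin{equation}\label{exponents}
 \theta\le a+2\quad\text{in case (i)},\qquad
 (p-2)\theta\le a+1,\ \ \theta\le a\quad\text{in case (ii)}.
\end{equation}
This is possible because hypothesis (i) says that $\frac2{2-p}<n$, and
(ii) implies that $\frac{2(p-2)}{p-4}<n-1$.

Put $\varrho_j=\lambda^{-j}$ and $I_j=[\varrho_{j+1},\varrho_j]$. Choose
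integers $i_j\ge0$ such that
\[
 \ell_j:=(\lambda')^{-i_j}\approx\varrho_j^{2/(\beta-1)},\qquad
 \text{so that}\quad\ell_j^{a'}\approx\varrho_j^\theta .
\]
Denoting by $\tau\in[-1,1]$ the affine coordinate on $I_j$, define
\[
 g(\varrho)=\varrho_j^{a}\max\{|\tau|,\ell_j\}^{a'}\ \text{ on }I_j,
 \qquad g(\varrho)=\frac1{\cos\varrho}\ \text{ for }1<\varrho<\frac\pi2 .
\]
Write points of $\R^n=\mathbb C\times\R^k$ as
$e^t(e^{i\varphi}\cos\varrho,\ \zeta\sin\varrho)$, with
$\zeta\in\mathbb S^{k-1}$, and consider the metric
\begin{equation}\label{metric}
 e^{2t}\big(dt^2+d\varrho^2+\sin^2\!\varrho\,|d\zeta|^2
 +g(\varrho)^{-2}d\varphi^2\big).
\end{equation}

We identify $\{\varrho\le1\}\subset\mathbb S^{n-1}$ with $\mathcal C$,
with its ends glued, through $\rho=\varrho\zeta$ and $s=\varphi/2\pi$.
For each $l<j$, apply the rescaled map $H'_{i_l}$ in the variables
$(\varrho,s)$ on every rectangle $I_l\times[mM^{-l},(m+1)M^{-l}]$. Then
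apply $H_j$. Extend the resulting map by the identity to
$\{\varrho>1\}$, and then to a $1$-homogeneous homeomorphism $\Phi_j$ of
$\R^n$.

In the metric \eqref{grushin}, both sides of each of these rectangles
have length comparable with $\varrho_l$. Hence $\Phi_j$ pulls back the
Euclidean metric to a metric comparable with \eqref{metric}, with $g$
replaced by $\varrho_j^a$ on $\{\varrho<\varrho_j\}$. Moreover
$\Phi_{j+1}=\Phi_j$ on $\{\varrho\ge\varrho_j\}$. The cones
$\Phi_j(\{\varrho<\varrho_j\})$ decrease, and their volume in the unit
ball is comparable with $\varrho_j^{k-a}$, which tends to zero. Thus
$\Phi=\lim\Phi_j$ maps $\{\varrho>0\}$ onto a set of full measure. We use
$(t,\varrho,\zeta,\varphi)$ as coordinates on this set.

\subsection{Reduction to two variables}

We look for $\bu=f(t,\varrho)e^{i\varphi}$, and write $f=1-v$. Let
$g_*=\min\{g,1\}$, and put
\[
 b=n-p>0,\qquad \omega=g^{-1}g_*^{p-2}\sin^{k-1}\varrho,\qquad
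 Dv=(\partial_tv,\partial_\varrho v).
\]

\begin{proposition}\label{planar}
There exist a Lipschitz function $v$ with values in $[0,1]$, and a vector
field $\sigma=(\sigma_1,\sigma_2)$, both defined on
$\R\times(0,\frac\pi2)$ and periodic in $t$, such that
\begin{gather}
 -(\partial_t+b)\sigma_1-\partial_\varrho\sigma_2\approx\omega g^2f,
 \label{P1}\\
 |\sigma|\approx\omega|Dv|,\qquad \sigma\cdot Dv\approx\omega|Dv|^2,
 \qquad\partial_\varrho v>0,\label{P2}\\
 |Dv|+gf\approx g_* .\label{P3}
\end{gather}
The component $\sigma_1$ is smooth in $t$, and $\sigma_2$ is locally
Lipschitz. Uniformly in $t$, we have $\sigma_2\to0$ at both ends of
$(0,\frac\pi2)$, $f\to1$ as $\varrho\to0$, and $f\to0$ as
$\varrho\to\frac\pi2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the layers.} On $I_j$ we have
$\omega\approx\varrho_j^{k-1+a(p-3)}\max\{|\tau|,\ell_j\}^{\mp\beta}$,
with the minus sign in case (i) and the plus sign in case (ii). We mark
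points $c_j$ where $\omega$ is large, and points $d_j$ where it is small.
In case (i), let $c_j$ be the midpoint of $I_j$ and $d_j=\varrho_j$. In
case (ii), let $c_j=\varrho_j$, and let $d_j$ be the midpoint of
$I_{j-1}$. Then $c_j\in D_j:=(d_{j+1},d_j)$. On $D_j$, up to a constant
factor, $\omega$ decreases with the distance from $c_j$ on either side.
Hence
\begin{equation}\label{mono}
 \Big|\int_{c_j}^\varrho\omega^{-1}\Big|
 \le\frac{c\varrho_j}{\omega(\varrho)}\qquad\text{for }\varrho\in D_j .
\end{equation}
Set
\[
 m_j=\int_{D_j}\omega,\qquad R_j=\int_{c_{j+1}}^{c_j}\omega^{-1},\qquad
 q=\lambda^{-k-a(p-1)}.
\]
Since $\beta>1$, we find that
$m_j\approx\varrho_j^{k+a(p-3)}\ell_j^{1-\beta}$ and
$R_j\approx\varrho_j^{2-k-a(p-3)}$ in case (i). In case (ii) the factor
$\ell_j^{1-\beta}$ moves from $m_j$ to $R_j$. Therefore
\begin{equation}\label{scales}
 m_jR_j\approx1,\qquad \int_{D_j}\omega g^2\approx q^j,\qquad
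 q^jR_j\approx\delta_j ,
\end{equation}
where $\delta_j=\varrho_j^{2a+2}$ in case (i), and
$\delta_j=\varrho_j^{2a}$ in case (ii).

On $D_j$ the ratio $g/\varrho_j^a$ lies between $\varrho_j^\theta/c$ and
$c$, and
$q^j/\omega\approx\varrho_j^{1+a}(g/\varrho_j^a)^{2-p}g$. Thus
\eqref{exponents} gives, in both cases,
\begin{equation}\label{small}
 \delta_j+q^j/\omega\le c\,g\qquad\text{on }D_j .
\end{equation}

\emph{Step 2: the flux.} For a small $\varepsilon\in(0,q^2/2)$ let
\[
 X_j(t)=q^j\big(1+(-1)^j(1-q)\cos\varepsilon t\big)\in[q^{j+1},2q^j].
\]
Let $Y_j$ be the periodic solution to
$Y_j'+bY_j=-(X_j-X_{j+1}+\varepsilon q^j)$. Explicitly, for some $t_0$,
\[
 Y_j(t)=-q^j\Big(\frac{1-q+\varepsilon}b
 +(-1)^j\frac{1-q^2}{\sqrt{b^2+\varepsilon^2}}
 \cos(\varepsilon t-t_0)\Big).
\]
Since $1-q^2>1-q$, we can fix $\varepsilon$ so small that $Y_j$ changes
sign. Let $\mu_j$ and $\mu_j^*$ be the primitives of $\omega$ and
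$\omega g^2$ on $D_j$, normalized to increase from $0$ to $1$. On
$\R\times D_j$ define
\[
 \sigma_1=\frac{Y_j\,\omega}{m_j},\qquad
 \sigma_2=X_{j+1}+(X_j-X_{j+1}+\varepsilon q^j)\mu_j
 -\varepsilon q^j\mu_j^* .
\]
Then $\sigma_2=X_j$ at $d_j$ and $\sigma_2=X_{j+1}$ at $d_{j+1}$, so
$\sigma_2$ is continuous. Also $q^{j+2}/2\le\sigma_2\le3q^j$. By
\eqref{scales},
\begin{equation}\label{source}
 -(\partial_t+b)\sigma_1-\partial_\varrho\sigma_2
 =\varepsilon q^j(\mu_j^*)'\approx\omega g^2 .
\end{equation}

\emph{Step 3: the function $v$.} Because $Y_j$ changes sign, there is a
periodic function $\psi_j$ with values in $[0,1]$ such that
\[
 \psi_j'=\frac{Y_j^+}{\int Y_j^+}-\frac{Y_j^-}{\int Y_j^-},
\]
where the integrals are taken over a period. Put
$v_j=\delta_j(1+\psi_j)$. By \eqref{scales}, the functions $v_j'$ and
$Y_j/m_j$ have the same sign and comparable absolute values. As
$\delta_{j+1}\le\delta_j/4$, we have $v_j-v_{j+1}\approx\delta_j$. Define
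\[
 v(t,\varrho)=v_{j+1}(t)+\frac{v_j(t)-v_{j+1}(t)}{R_j}
 \int_{c_{j+1}}^\varrho\omega^{-1}
 \qquad\text{for }c_{j+1}\le\varrho\le c_j .
\]
On $\R\times D_j$, relations \eqref{scales} and \eqref{mono} give
\[
 \partial_\varrho v\approx\frac{q^j}\omega\approx\frac{\sigma_2}\omega,
 \qquad |\partial_tv-v_j'|\le c\varrho_j\,\partial_\varrho v,
 \qquad v+|\partial_tv|\le c\delta_j .
\]
Thus $\sigma/\omega$ is obtained from $(v_j',\partial_\varrho v)$ by
multiplying each component by a factor comparable with $1$. The latter
vector differs from $Dv$ by at most $c\varrho_j|Dv|$. Hence \eqref{P2}
holds on $\R\times D_j$ for $j\ge j_0$, if $j_0$ is large. We may also
assume that $f\ge\frac12$ there. Then \eqref{P1} and \eqref{P3} follow
from \eqref{source} and \eqref{small}.

\emph{Step 4: the outer region.} We keep these definitions for
$\varrho<d:=d_{j_0}$. For $\varrho\ge d$ we set
\[
 f=f(t,d)\frac{\cos\varrho}{\cos d},\qquad \sigma_1=0,\qquad
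 \sigma_2=X_{j_0}(t)\frac{\cos\varrho}{\cos d}.
\]
In this region $\omega\approx\sigma_2\approx f\approx1/g\approx
\cos\varrho$. Moreover
$\partial_\varrho v\approx-\partial_\varrho\sigma_2\approx g_*\approx1$
and $|\partial_tv|\le c$. So \eqref{P1}--\eqref{P3} hold here as well.
The limits at the two ends are clear from the formulas.
\end{proof}

\subsection{Proof of Theorem \ref{counter}, concluded}

Let $\bu=(fe^{i\varphi})\circ\Phi^{-1}$, with $f$ as in Proposition
\ref{planar}. This map is the a.e.\ limit of
\[
 \bu_j=\big(f(t,\max\{\varrho,\varrho_j\})e^{i\varphi}\big)\circ
 \Phi_j^{-1},
\]
and $|\nabla\bu_j|\le c/|x|$ uniformly in $j$, by \eqref{P3}. Since
$p<n$, it follows that $\bu\in W^{1,p}_{\rm loc}(\R^n)$ and
$|\nabla\bu|\le c/|x|$. More precisely, \eqref{metric} and \eqref{P3}
show that
\begin{equation}\label{size}
 |\nabla\bu|\approx e^{-t}g_*\qquad\text{a.e.}
\end{equation}
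We have $|\bu|\le1$. Furthermore, $|\bu|\ge\frac12$ on one open cone with
vertex at the origin, and $|\bu|\le\frac14$ on another. So $\bu$ has no
limit at the origin.

It remains to find the coefficients. Let $Z=\sigma/\omega$. By
\eqref{P2}, the symmetric $2\times2$ matrix
\[
 \mathsf S=\frac{Z\otimes Z}{Z\cdot Dv}+I-\frac{Dv\otimes Dv}{|Dv|^2}
\]
is bounded and uniformly positive definite, and
$\omega\,\mathsf S\,Df=-\sigma$. By \eqref{P1}, there is a function
$\mathsf c(t,\varrho)\approx1$ such that $U=fe^{i\varphi}$ satisfies
\begin{equation}\label{model}
 \Div_{(t,\varrho)}\big(e^{bt}\omega\,\mathsf S\,DU\big)
 +\partial_\varphi\big(e^{bt}\omega\,\mathsf c\,g^2\,
 \partial_\varphi U\big)=0\qquad\text{for }0<\varrho<\tfrac\pi2 .
\end{equation}
The volume density of \eqref{metric} is $e^{nt}g^{-1}\sin^{k-1}\varrho$.
Hence \eqref{model} is an equation in divergence form for this metric.
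In an orthonormal frame adapted to the variables $(t,\varrho)$, $\zeta$,
$\varphi$, its coefficient matrix is
$(e^{-t}g_*)^{p-2}\operatorname{diag}(\mathsf S,I,\mathsf c)$.
Transporting it by $\Phi$ and using \eqref{size}, we obtain
\begin{equation}\label{final}
 \Div(\nabla\bu\,\sB)=0,\qquad
 \sB\ \text{symmetric},\qquad \sB\approx|\nabla\bu|^{p-2}I ,
\end{equation}
on the image of $\{0<\varrho<\frac\pi2\}$.

Equation \eqref{final} holds weakly in all of $\R^n$. To see this, take a
test function supported away from the origin, and integrate by parts
over $\{\epsilon<\varrho<\frac\pi2-\epsilon\}$. The boundary terms tend
to zero with $\epsilon$, because $\sigma_2\to0$ at both ends. The origin
is removable, since $|\nabla\bu\,\sB|\le c|x|^{1-p}$ and $p<n$.

Finally, put $\sA=(\nabla\bu\,\sB\cdot\nabla\bu)^{\frac{2-p}p}\,\sB$.
This matrix is defined a.e., it satisfies \eqref{ell} for some $\Lambda$
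by \eqref{final}, and $\bA(x,\nabla\bu)=\nabla\bu\,\sB$. Thus $\bu$ solves
\eqref{sys} with $\bF=0$. \qed

\end{document}
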